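# Lane–Emden stars along every expansive orbit of the Newtonian N-body problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $6/5<\gamma\le2$. Take any $N$ Lane–Emden stars and any solution of Newton's $N$-body problem, with the same masses, whose mutual distances tend to infinity. We construct a classical solution of the compressible Euler–Poisson free boundary problem, defined for all large times, that converges to these stars moving along this orbit. The orbit may be hyperbolic, parabolic or mixed. The stars may be stable, mass-critical or unstable.

## 1. Introduction

Put $n=1/(\gamma-1)\in[1,5)$. After normalizing constants, a polytropic self-gravitating gas in $\mathbb R^3$ satisfies
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \rho(\partial_tu+u\cdot\nabla u)+\frac{\nabla\rho^\gamma}{n+1}+\rho\nabla\phi=0,\qquad \phi=-|x|^{-1}*\rho. \tag{EP}$$
In a *classical solution with physical vacuum boundary*, the domain $\{\rho>0\}$ moves with the fluid, $u$ and the enthalpy $\rho^{1/n}$ are $C^1$ up to its boundary, and $\rho^{1/n}$ vanishes there with nonzero normal derivative.

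A *Lane–Emden star* is a static solution $\bar\rho=w^n\mathbf 1_B$, where $B=B(0,R)$ and $w$ is a positive radial solution of
$$\Delta w+4\pi w^n=0\ \text{ in }B,\qquad w|_{\partial B}=0.$$
There is one for every $w(0)>0$ [Ch]. The radial ODE gives $w\in C^3(\bar B)$ and $w'<0$ on $(0,R]$. Every positive mass occurs if $\gamma\ne4/3$.

Let $K(x)=x/|x|^3$ and $q_{jk}=q_j-q_k$. A solution of
$$\ddot q_j=-\sum_{k\ne j}m_kK(q_{jk}),\qquad 1\le j\le N, \tag{N}$$
is *expansive* if all $|q_{jk}(t)|\to\infty$ as $t\to\infty$. Then $\min|q_{jk}|\asymp t^\kappa$, with $\kappa=1$ for hyperbolic motions and $\kappa=2/3$ otherwise (Lemma 1).

The multi-soliton problem for (EP) asks whether actual gaseous stars can follow such an orbit forever, neither dispersing nor breaking down under tidal forces.

### Previous results

Global existence of strong solutions to (EP) is largely open; see [CCL]. The best results we know for several bodies are these.

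* Parmeshwar [P] constructed open sets of global $N$-star solutions for integer $n\ge2$ or $\gamma<14/13$. These stars have small density and expand linearly, so they disperse.
* McCann [Mc] constructed uniformly rotating binaries; see also Jang–Seok [JS]. Campos–del Pino–Dolbeault [CPD] constructed $N$-body relative equilibria in stellar dynamics. These solutions are stationary in a rotating frame.
* Miao–Shahshahani [MSh] followed two *incompressible* bodies of equal mass, arriving from infinity with nonzero speed, up to their closest approach.

For the semilinear Hartree equation, multi-solitons along expansive orbits were constructed by Krieger–Martel–Raphaël [KMR] and Wu [W]. The mass-critical case is due to Gómez–Schmid–Wu [GSW] and Schmid–Wu [SW]. The parabolic results in [KMR, W, GSW] require identical solitons within a cluster.

### The result

**Theorem.** *Let $6/5<\gamma\le2$ and $N\ge2$. Let $\bar\rho_1,\dots,\bar\rho_N$ be Lane–Emden stars on balls $B_j$, with masses $m_j$. Let $q$ be any expansive solution of (N), and let $0<\epsilon<1/5$.*

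*Then, for some $T$, (EP) has an irrotational classical solution on $[T,\infty)$ with physical vacuum boundary. It consists of $N$ disjoint bodies. The $j$-th density is the push-forward of $\bar\rho_j$ by the flow map*
$$\eta_j(t,y)=q_j(t)+z_j(t)+y+\xi_j(t,y),\qquad y\in B_j,\qquad \int\bar\rho_j\,\xi_j\,dy=0,$$
*and for every $l\ge0$*
$$\|\partial_t^l\xi_j(t)\|_{H^3(B_j)}\le C_l\,t^{-3\kappa-l},\qquad |\partial_t^lz_j(t)|\le C_l\,t^{2-7\kappa+\epsilon-l}. \tag{1}$$
*In particular,*
$$\Big\|\rho(t)-\sum_j\bar\rho_j(\cdot-q_j(t))\Big\|_{L^1\cap L^\infty}\lesssim t^{-3\kappa}.$$
*With $L_j$ the linearized force operator of Section 3, the deformation obeys the law of the static tide:*
$$L_j\xi_j+\sum_{k\ne j}m_k\,DK(q_{jk})\,y=O(t^{-4\kappa})\quad\text{in }H^2(B_j). \tag{2}$$

For $N=2$, (2) shows that the rate $t^{-3\kappa}$ in (1) is attained. To our knowledge, the theorem is new even for two identical stable stars on a Kepler hyperbola. It needs no equality of masses and no nondegeneracy of central configurations. It includes the stars with $\gamma<4/3$, which are unstable [J]. We make no claim about uniqueness or stability of the solutions.

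### Method

We start from the idea of [GSW], which goes back to [KMR, W]. One expands the long-range interaction in multipoles and inverts the linearized operator of each soliton. The solvability conditions on its kernel give Newton's law. At the mass-critical exponent, the scaling direction requires additional modulation.

Those papers truncate the expansion and finish with a semilinear energy estimate. That step is not available for our quasilinear, degenerate problem. We instead carry out the whole expansion in a Banach algebra of Laplace transforms in time, in the spirit of Borel summation for ODEs [Co]. On $e^{-pt}$, the hyperbolic operator $\partial_t^2+L$ becomes $p^2+L$. Together with the vorticity law this is elliptic, uniformly in $p$, so a contraction argument closes without loss of derivatives.

Function spaces below are complexified, and $\|\cdot\|$ denotes the $L^2$ norm. We extend $K$ holomorphically as $x(x\cdot x)^{-3/2}$ where $\operatorname{Re}(x\cdot x)>0$.

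## 2. Expansive orbits in complex time

We use the theorem of Marchal and Saari [MSa] in the following form: a solution of (N) on $[t_0,\infty)$ whose mutual distances are bounded below satisfies $q_j=a_jt+O(t^{2/3})$ for some $a_j\in\mathbb R^3$.

**Lemma 1.** *Let $q$ be expansive. There are $T_0$ and distinct pairs $(a_j,b_j)\in\mathbb R^3\times\mathbb R^3$ such that $q$ extends holomorphically to a neighbourhood of*
$$S=\{|t|\ge T_0,\ |\arg t|\le3\pi/4\},$$
*and $q_j(t)=a_jt+b_jt^{2/3}+o(|t|^{2/3})$ in $S$.*

The convergence of a parabolic cluster's shape for real $t$ is due to Wang and Yu [WY]. Step 2 reproduces their argument, which builds on [HJ].

*Proof. Step 1: compactness.* Consider a cluster, that is, a maximal set of at least two bodies with the same $a_j$. Let $x$ be its configuration relative to its centre of mass, and let $U=\sum_{j<k}m_jm_k/|x_j-x_k|$. In the mass inner product,
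$$\ddot x=\nabla U(x)+O(t^{-7/3}),\qquad x=O(t^{2/3}).$$
Since $\ddot x$ is bounded, interpolation gives $\dot x=O(t^{1/3})$. Hence $e=\frac12|\dot x|^2-U=e_\infty+O(t^{-1})$.

The function $I=|x|^2$ satisfies $\ddot I=4e+2U+O(t^{-5/3})$. Since $U\to0$ and $I=O(t^{4/3})$, we have $e_\infty=0$. Since $U\gtrsim t^{-2/3}$, we then have $\ddot I\ge U$ for large $t$. Convexity gives
$$\dot I=O(t^{1/3}),\qquad \int_t^{2t}U\lesssim t^{1/3}.$$

Write $x=t^{2/3}s(\tau)$, with $\tau=\log t$. Then
$$s''+\tfrac13s'=\nabla\Psi(s)+O(e^{-\tau}),\qquad \Psi=U+|s|^2/9.$$
The quantity
$$\tfrac12|s'|^2-\Psi(s)=t^{2/3}e-\tfrac23s\cdot s'-\tfrac13|s|^2$$
is bounded, and its derivative is at most $-\frac16|s'|^2+Ce^{-2\tau}$. Thus $s'\in L^2$, so $s$ varies by $o(1)$ on unit intervals. The averages of $U(s)$ on these intervals are bounded. Therefore $s$ stays in a compact collision-free set, and $s'$ is bounded.

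*Step 2: convergence.* Put $D=|s'|+|\nabla\Psi(s)|+e^{-\tau}$. For small $c>0$ and large $C$, the bounded function
$$\mathcal L=\tfrac12|s'|^2-\Psi(s)-c\,\nabla\Psi(s)\cdot s'+Ce^{-2\tau}$$
satisfies $-\mathcal L'\gtrsim D^2$. As $D$ is Lipschitz, $D\to0$. Hence $\mathcal L\to\mathcal L_\infty$ and $\Psi(s)\to-\mathcal L_\infty$.

Łojasiewicz's gradient inequality, applied on the compact limit set, gives $|\Psi(s)+\mathcal L_\infty|^\mu\lesssim|\nabla\Psi(s)|$ for some $\mu\in[\frac12,1)$. Consequently $(\mathcal L-\mathcal L_\infty)^\mu\lesssim D$, and $-((\mathcal L-\mathcal L_\infty)^{1-\mu})'\gtrsim D$. So $D$ is integrable, and $s$ converges to a collision-free configuration.

*Step 3: continuation.* Cluster centres and single bodies have acceleration $O(t^{-2})$. Therefore $Q_j=t^{-2/3}(q_j-a_jt)$ satisfies $(Q_j,Q_j')\to(b_j,0)$, with $b_j\ne b_k$ when $a_j=a_k$. With $\varepsilon=e^{-\tau/3}$, we have $\varepsilon'=-\varepsilon/3$ and
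$$Q_j''+\tfrac13Q_j'-\tfrac29Q_j=-\sum_{k\ne j,\ a_k=a_j}m_kK(Q_{jk})-\varepsilon^2\sum_{a_k\ne a_j}m_kK(a_{jk}+\varepsilon Q_{jk}).$$
This is an autonomous analytic system, and our solution converges to a point, which must be an equilibrium. Solutions starting sufficiently near it exist for complex times of modulus at most $\pi$, and they tend uniformly to the equilibrium as their data do. Thus $Q$ extends to a half-strip $|\operatorname{Im}\tau|<\pi$, where $Q\to b$ uniformly. ∎

## 3. The force operator of one star

Fix a star of mass $m$. Write $r=|y|$ and $\langle f\rangle=m^{-1}\int\bar\rho f$. Define
$$Y=H^2(B),\qquad Z=\{g\in Y:\ w\nabla g\in Y\},\qquad X=\{\xi\in Y:\ D\xi\in Z\}.$$
The spaces $Y$ and $Z$ are Banach algebras, and
$$\|g\|_Z\simeq\|g\|_{H^2}+\|wD^3g\|,\qquad \|\xi\|_X\simeq\|\xi\|_{H^3}+\|wD^4\xi\|.$$
Polynomials are dense in $X$ and in $Y_1=\{f\in Y:\operatorname{curl}f\in Z\}$. To see this, replace $f(y)$ by $f(sy)$ with $s\uparrow1$, using $w(y)\le w(sy)$. Then mollify and approximate in $C^4(\bar B)$.

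For $\eta=\mathrm{id}+\xi$ and $J=\det D\eta$, the pressure and self-gravity terms in Lagrangian coordinates are
$$F(\xi)=(D\eta)^{-\mathsf T}\nabla(wJ^{-1/n})+G(\xi),\qquad G(\xi)(y)=\int_BK(\eta(y)-\eta(y'))\,\bar\rho(y')\,dy'.$$
The Lane–Emden equation gives $F(0)=0$.

**Lemma 2.** *$F$ is bounded and holomorphic from a ball about $0$ in $X$ to $Y$. For every $\varepsilon>0$,*
$$\|DG(0)\xi\|_Y\le\varepsilon\|\xi\|_X+C_\varepsilon\|\xi\|_Y.$$

*Proof.* The claim for the pressure follows from the algebra properties. For $G$ we use the larger space $X'=\{\xi\in W^{2,4}:wD^3\xi\in L^2\}$, in which $X$ embeds compactly.

For $\xi$ small in $X'$, the kernel $k(y,y')=K(\eta(y)-\eta(y'))$ is $O(|y-y'|^{-2})$. So $\mathcal Kg=\int_Bk\,g\,dy'$ is bounded on $L^2$. Also
$$\int_{|y'|=r'}\frac{dS(y')}{|y-y'|^2}=\frac{2\pi r'}{r}\log\frac{r+r'}{|r-r'|} \tag{3}$$
is bounded in $L^2(B)$, uniformly for $r'\le R$.

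Let $A=(D\eta)^{-1}$. Regularize $K$ as $x(x\cdot x+\varepsilon^2)^{-3/2}$, integrate by parts, and let $\varepsilon\to0$. For $g\in W^{1,1}$ this gives
$$\partial_a\mathcal Kg=\partial_a\eta_i\Big(\mathcal K\big[\partial_l(A_{li}g)\big]-\int_{\partial B}k\,\nu_lA_{li}\,g\,dS\Big). \tag{4}$$
Thus $\partial_aG=\partial_a\eta_i\,\mathcal Kg_i$, where $g_i=\partial_l(A_{li}\bar\rho)$. Since $n\ge1$, the function $g_i$ has bounded trace, and
$$|\nabla(Ag_i)|\lesssim w|D^3\xi|+|D^2\xi|^2+1+(n-1)w^{n-2}.$$
The first three terms are in $L^2$. The last is an integrable function of $r$, so its contribution is controlled by (3) and Minkowski's inequality. The boundary term is also controlled by (3). A second use of (4) therefore bounds $\mathcal Kg_i$ in $H^1$.

As $D\eta\in W^{1,4}$ is a multiplier on $H^1$, the map $G$ is bounded into $H^2$. It is holomorphic into $L^2$, hence also into $H^2$. The last assertion follows from the compactness of $X\subset X'$ and Ehrling's lemma. ∎

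For real $\xi$, the total internal force vanishes, so $\langle F(\xi)\rangle=0$. Moreover
$$(I+D\xi^{\mathsf T})F(\xi)=\nabla\Big(wJ^{-1/n}-\int_B\frac{\bar\rho(y')\,dy'}{|\eta(y)-\eta(y')|}\Big). \tag{5}$$
By analytic continuation, the left side is curl-free for complex $\xi$ too.

Set $L=DF(0)$. Linearizing (5) gives $L\xi=\nabla(h_\xi+V_\xi)$, where
$$h_\xi=-\tfrac wn\operatorname{div}\xi-\xi\cdot\nabla w,\qquad \sigma_\xi=-\operatorname{div}(\bar\rho\xi)=nw^{n-1}h_\xi\mathbf 1_B,\qquad V_\xi=-|x|^{-1}*\sigma_\xi.$$
Since $\int\bar\rho\,\zeta\cdot L\xi=\int\sigma_\zeta(h_\xi+V_\xi)$, the operator $L$ is symmetric in $L^2(\bar\rho\,dy)$.

The next fact is classical; compare [LZ].

**Lemma 3.** *The curl-free kernel of $L$ in $X$ is spanned by the constant fields and, if $n=3$, the field $y$.*

*Proof.* Constants are in the kernel by translation invariance. If $n=3$, scaling gives
$$F(sy+\zeta)=(1+s)^{-2}F\big(\zeta/(1+s)\big), \tag{6}$$
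so $Ly=0$.

Conversely, let $\xi$ be real and curl-free, with $L\xi=0$. Then $h+V$ is constant in $B$. Put $\mathcal V=4\pi nw^{n-1}\mathbf 1_B$. Each spherical harmonic coefficient of $V$ of degree $\ell\ge1$ solves
$$V_\ell''+\tfrac2rV_\ell'-\tfrac{\ell(\ell+1)}{r^2}V_\ell+\mathcal VV_\ell=0\quad\text{on }(0,\infty).$$
If $\bar\phi$ is the potential of the star, then $\psi=\bar\phi'>0$ solves this equation for $\ell=1$. Writing $V_\ell=\psi\chi$ and integrating by parts gives
$$\int_0^\infty\psi^2\big(r^2\chi'^2+(\ell(\ell+1)-2)\chi^2\big)\,dr=0.$$
The boundary terms vanish because $V_\ell=O(r)$ at $0$ and $V_\ell=O(1/r)$ at infinity, with the corresponding derivative bounds. So $V_\ell=0$ for $\ell\ge2$, and in $B$ each $V_1$ is a multiple of $w'$. After subtracting a constant from $\xi$, the function $h$ is radial.

Now $h$ is a regular radial solution of $\Delta h+\mathcal Vh=0$ in $B$. Hence it is a multiple of $h_*=2w+(n-1)rw'$. We have $\int\sigma=0$, whereas $\int_B nw^{n-1}h_*=(3-n)m$. So $h=0$ if $n\ne3$. If $n=3$, we obtain $h=0$ after subtracting a multiple of $y$. Finally, writing $\xi=\nabla\varphi$, we get $\int\bar\rho|\xi|^2=\int\varphi\sigma=0$. ∎

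## 4. A uniform resolvent estimate

Write $L=\mathcal A_w+DG(0)$, where
$$\mathcal A_w\xi=-\tfrac1n\nabla(w\operatorname{div}\xi)-D\xi^{\mathsf T}\nabla w.$$

**Lemma 4.** *Uniformly for $\lambda\ge0$ and $\xi\in X$,*
$$\|\xi\|_X+\lambda\|\xi\|_Y\lesssim\mathcal D:=\|(\lambda+\mathcal A_w)\xi\|_Y+\|\operatorname{curl}\xi\|_Z+\|\xi\|_Y. \tag{7}$$
*The same holds uniformly for the weights $w_s=(1-s)(R^2-r^2)+sw$, $0\le s\le1$.*

*Proof.* We may take $\xi$ real and smooth. We use only that the weight is radial, nonincreasing, $C^3$, comparable to $R-r$, and satisfies $w-rw'/2\ge c>0$.

*Step 1: a scalar estimate.* Let $\mu\ge0$, $b\ge1$, and
$$g=\mu v-w\Delta v-b\nabla w\cdot\nabla v.$$
Use the Rellich multiplier $\Lambda v=y\cdot\nabla v+\frac32v$. Integration by parts gives
$$\int g\,\Lambda v=\frac{\mu R}2\int_{\partial B}v^2+\int\Big(w-\frac{rw'}2\Big)|\nabla v|^2+(b-1)\int\Big(-rw'v_r^2-\frac32v\,\nabla w\cdot\nabla v\Big).$$
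Therefore, uniformly in $\mu$,
$$\|\nabla v\|\lesssim\|g\|+\|v\|. \tag{8}$$

*Step 2: a triangular system.* Put $U_{ijk}=\partial_i\partial_j\xi_k$. Differentiate $n(\lambda+\mathcal A_w)\xi$ twice, and exchange indices at the cost of derivatives of $\operatorname{curl}\xi$. This yields
$$n\lambda U_{ijk}-w\Delta U_{ijk}-n\nabla w\cdot\nabla U_{ijk}-\partial_iw\,\partial_lU_{ljk}-\partial_jw\,\partial_lU_{ilk}-\partial_kw\,\partial_lU_{ijl}=g_{ijk}, \tag{9}$$
where
$$|g|\lesssim|D^2(\lambda+\mathcal A_w)\xi|+w|D^3\operatorname{curl}\xi|+|D^2\operatorname{curl}\xi|+|D^2\xi|+|D\xi|.$$
In particular $\|g\|\lesssim\mathcal D$.

Let $\Omega_0=y$ and $\Omega_a=e_a\times y$ for $a=1,2,3$. Then $\sum_{a=0}^3\Omega_a\otimes\Omega_a=r^2I$, and $\Omega_a\cdot\nabla w=0$ for $a\ne0$. Put $v_{abc}=U_{ijk}\Omega_a^i\Omega_b^j\Omega_c^k$. We have
$$\partial_iw\,\partial_lU_{ljk}\,\Omega_a^i\Omega_b^j\Omega_c^k=\delta_{a0}\frac{w'}r\sum_{a'=0}^3\Omega_{a'}\cdot\nabla v_{a'bc}+O(|U|),$$
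and similarly for the other two indices. The factor $w'/r$ is bounded, and $(w'/r)\Omega_0=\nabla w$.

Suppose exactly $\nu$ of the indices $a,b,c$ are zero. Contracting (9) gives
$$\big|\big(n\lambda-w\Delta-(n+\nu)\nabla w\cdot\nabla\big)v_{abc}\big|\lesssim|g|+|U|+w|\nabla U|+\sum|\nabla v_{a'b'c'}|,$$
where the sum is over triples with $\nu-1$ zeros. It is empty if $\nu=0$. By (8) and induction on $\nu$, all $\|\nabla v_{abc}\|\lesssim\mathcal D+\|w\nabla U\|$. Since $r^3|\nabla U|\lesssim\sum|\nabla v_{abc}|+|U|$ and $r^3+w\gtrsim1$, we obtain
$$\|\nabla U\|\lesssim\mathcal D+\|w\nabla U\|. \tag{10}$$

*Step 3: conclusion.* Put $\mathcal D_1=\mathcal D+\|\nabla U\|$. By (9), $\|n\lambda U-w\Delta U\|\lesssim\mathcal D_1$. Testing with $U$ gives $\lambda\|U\|\lesssim\mathcal D_1$, and hence $\|w\Delta U\|\lesssim\mathcal D_1$. It follows that
$$\|w\nabla U\|^2=-\int U\cdot(w^2\Delta U+2w\nabla w\cdot\nabla U)\lesssim\mathcal D\,\mathcal D_1.$$
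With (10), this gives $\mathcal D_1\lesssim\mathcal D$. The $H^2$ estimate for the Dirichlet Laplacian, applied to $wU$, gives $\|wD^2U\|\lesssim\mathcal D$. Thus $\|\xi\|_X\lesssim\mathcal D$. The bound on $\lambda\|\xi\|_Y$ follows because $\mathcal A_w:X\to Y$ is bounded. ∎

**Lemma 5.** *There is $\lambda_0>0$ such that $\lambda+L:X\to Y_1$ is an isomorphism for all $\lambda\ge\lambda_0$.*

*Proof.* Let $d=R^2-r^2$ and
$$L^0\xi=-\nabla\big(\tfrac dn\operatorname{div}\xi+\xi\cdot\nabla d\big)=\mathcal A_d\xi+2\xi.$$
The operators $L^s=(1-s)L^0+sL$ have curl-free range. By Lemmas 2 and 4, estimate (7) holds uniformly with $L^s$ in place of $\mathcal A_w$. For large $\lambda$, the last term of $\mathcal D$ is absorbed. Since $\operatorname{curl}(\lambda+L^s)\xi=\lambda\operatorname{curl}\xi$, the maps $\lambda+L^s:X\to Y_1$ are bounded below, uniformly in $s$.

The injective map $\lambda+L^0$ preserves the polynomial fields of degree at most $k$, for each $k$. Its closed range thus contains all polynomial fields, and so equals $Y_1$. The method of continuity finishes the proof. ∎

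On curl-free fields in $Y$, the operator $(\lambda_0+L)^{-1}$ is compact. The eigenvalues of $L$ on these fields are real and exceed $-\lambda_0$. Hence the curl-free eigenfunctions with eigenvalue $\le0$ span a finite-dimensional space
$$\mathbb C^3\oplus W_0\oplus W_-\subset X.$$
Here $W_-$ corresponds to the negative eigenvalues. By Lemma 3, $W_0=\mathbb Cy$ if $n=3$, and $W_0=0$ otherwise.

Let $P_0$, $P_-$ and $\Pi$ be the $L^2(\bar\rho\,dy)$-orthogonal projections onto $W_0$, onto $W_-$, and onto the complement of the whole sum. They are bounded on $X$ and $Y$ and commute with $L$. Also $\operatorname{curl}\Pi f=\operatorname{curl}f$. Set $P=\Pi+P_-$.

**Proposition 6.** *There is $\theta\in(0,\pi/8]$ such that, for every $p$ in*
$$\Sigma=\{p\ne0:|\arg p|\le\theta\}$$
*and every $f\in\Pi Y_1$, the equation $(p^2+L)\xi=f$ has a unique solution in $\Pi X$. Uniformly in $p$,*
$$\|\xi\|_X+|p|^2\|\xi\|_Y\lesssim\|f\|_Y+|p|^{-2}\|\operatorname{curl}f\|_Z.$$

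*Proof.* We claim that, for $\lambda\ge0$ and $\xi\in\Pi X$,
$$\|\xi\|_X+|\lambda|\,\|\xi\|_Y\lesssim\|(\lambda+L)\xi\|_Y+\|\operatorname{curl}\xi\|_Z. \tag{11}$$
For large $\lambda$, this follows from (7) and Lemma 2. If it failed for bounded $\lambda$, then (7) and the compactness of $X\subset Y$ would give a nonzero curl-free $\xi\in\Pi X$ with $(\lambda+L)\xi=0$ for some $\lambda\ge0$. This contradicts the definition of $\Pi$.

For small $\theta$, estimate (11) extends to $|\arg\lambda|\le2\theta$, by absorbing $|\operatorname{Im}\lambda|\,\|\xi\|_Y$. Taking $\lambda=p^2$ and using $p^2\operatorname{curl}\xi=\operatorname{curl}f$ gives the stated bound. Surjectivity follows from Lemma 5 and the method of continuity in $\lambda$. ∎

Fix one $\theta$ that works for all $N$ stars.

## 5. A calculus of Laplace transforms

Let $\mathcal H$ be a separable Hilbert space. Up to equivalent norms, $X,Y,Z$ are such spaces. Consider $\mathcal H$-valued measures $\hat u$ on $\Sigma$ for which $e^{-pT}\hat u$ has finite variation. For $t\ge T$, set
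$$u(t)=\int e^{-pt}\,d\hat u(p),\qquad [u](t)=\int e^{-t\operatorname{Re}p}\,d|\hat u|(p),\qquad \|u\|_\beta=\sup_{t\ge T}t^\beta[u](t).$$
The measures with $\|u\|_\beta<\infty$ form a Banach space $\mathcal M_\beta(\mathcal H)$.

Different measures may represent the same function. All operations and norms below are defined on measures, while differential equations are asserted for the represented functions. **All constants are independent of large $T$.**

A bounded multilinear map $\mathcal B$ acts by convolution, since $\Sigma+\Sigma\subset\Sigma$, and
$$[\mathcal B(u_1,\dots,u_l)]\le\|\mathcal B\|\,[u_1]\cdots[u_l].$$
The operators $\partial_t^2$ and $\partial_t^{-2}$ multiply the measure by $p^2$ and $p^{-2}$. Since $\operatorname{Re}p\le|p|\le2\operatorname{Re}p$,
$$\|\partial_t^{-2}u\|_\beta\lesssim\|u\|_{\beta+2}\quad(\beta>0),\qquad \|\partial_t^lu(t)\|_{\mathcal H}\lesssim_l t^{-l}[u](t/2)\quad(t\ge2T). \tag{12}$$

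**Lemma 7.** *(a) Let $\Phi$ be a Banach-valued holomorphic function near $S$, of norm at most $C_\Phi|t|^{-\beta}$, where $\beta>0$. Then $\Phi$ is the Laplace transform of a density on $(0,\infty)$, with $[\Phi](t)\lesssim C_\Phi t^{-\beta}$ for $t\ge2T_0$. If $\Phi=o(|t|^{-\beta})$, then $[\Phi]=o(t^{-\beta})$.*

*(b) Let $\Phi(t,u_1,u_2)$ be holomorphic and $O(|t|^{-\beta})$, for $t\in S$ and $(u_1,u_2)$ in a fixed ball about $0$. Suppose it vanishes to order $k\ge0$ on $\{u_1=0\}$. If $[u_1](T)+[u_2](T)$ is small, then $\Phi(t,u_1(t),u_2(t))$ is represented by a measure depending holomorphically on $(\hat u_1,\hat u_2)$, and*
$$[\Phi(\cdot,u_1,u_2)]\lesssim t^{-\beta}[u_1]^k.$$
*The same holds with $\beta=0$ if $\Phi$ is independent of $t$ and $k\ge1$.*

*Proof.* (a) Put
$$\hat\Phi(p)=\frac1{2\pi i}\int_{\partial S}e^{p\tau}\Phi(\tau)\,d\tau,$$
with $\partial S$ oriented upwards. Fubini's theorem and Cauchy's formula give $\int_0^\infty e^{-pt}\hat\Phi(p)\,dp=\Phi(t)$ for $t>T_0$.

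For $p\ge1/T_0$, we have $\hat\Phi(p)=O(C_\Phi e^{pT_0})$. For $p<1/T_0$, move the circular part of the contour to $|\tau|=1/p$. This bounds $\hat\Phi(p)$ by $Cp^{\beta-1}$ times the supremum of the norm of $\tau^\beta\Phi(\tau)$ over $|\tau|\ge1/p$. Both claims follow by integration in $p$.

(b) Expand $\Phi=\sum_l\Phi_l(t)(u,\dots,u)$, with $\Phi_l(t)$ symmetric and $l$-linear. By Cauchy's estimates and polarization, $\Phi_l(t)$ has norm at most $C^{l+1}|t|^{-\beta}$. Apply (a) to each $\Phi_l$ and convolve. On substituting $u=(u_1,0)+(0,u_2)$, only terms with at least $k$ factors $u_1$ remain. The series converges geometrically and gives the bound. ∎

For solutions and sources, respectively, define
$$[\xi]_\sharp=[\xi]_X+[\ddot\xi]_Y,\qquad [f]_\flat=[f]_Y+[\partial_t^{-2}\operatorname{curl}f]_Z.$$

**Lemma 8.** $[D\xi^{\mathsf T}\ddot\xi]_\flat\lesssim[\xi]_\sharp^2$.

*Proof.* The bound in $Y$ is immediate. The curl is $\sum_i\nabla\ddot\xi_i\times\nabla\xi_i$. Its measure is the image under $(p,p')\mapsto p+p'$ of
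$$p^2\sum_i\nabla\hat\xi_i(dp)\times\nabla\hat\xi_i(dp').$$
By antisymmetry, we may replace $p^2$ by $(p^2-p'^2)/2$. After division by $(p+p')^2$, the multiplier is $(p-p')/(2(p+p'))$. Its modulus is at most $1/2$ on $\Sigma\times\Sigma$. Since $Z$ is an algebra, the claim follows. ∎

This cancellation is Cauchy's form of vorticity conservation. It is used similarly for Taylor series in time in [FZ].

**Lemma 9.** *There is a linear map $f\mapsto\zeta$, with $\zeta$ valued in $PX$, such that $\ddot\zeta+L\zeta=Pf$. For $0<\beta\le3$, the bound $[f]_\flat\le t^{-\beta}$ implies $[\zeta]_\sharp\lesssim t^{-\beta}$.*

*Proof.* On $\Pi f$, multiply the density of the measure by $(p^2+L)^{-1}$ and use Proposition 6.

On $W_-$ we must solve finitely many scalar equations $\ddot a-p_0^2a=g$, with $p_0>0$. Fix $c>0$ such that the disc $|p-p_0|\le2c$ lies in $\Sigma$. Divide the part of $\hat g$ on $|p-p_0|>c$ by $p^2-p_0^2$. There $(1+|p|^2)/|p^2-p_0^2|$ is bounded.

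For $|p-p_0|\le c$, the equation with source $e^{-pt}$ has the solution
$$\frac{e^{-pt}-e^{-pT}e^{-p_0(t-T)}}{p^2-p_0^2}=\frac{e^{-pT}}{2\pi i\,(p+p_0)}\oint_{|\omega-p_0|=2c}\frac{e^{-\omega(t-T)}\,d\omega}{(\omega-p)(\omega-p_0)}.$$
The right side also covers $p=p_0$. Integrating against $\hat g$ gives a measure on the circle. With $c'=p_0-2c>0$, it satisfies
$$[a]+[\ddot a]\lesssim[g](T)\,e^{-c'(t-T)}\le\|g\|_\beta\,t^{-\beta}$$
as soon as $T\ge3/c'$. ∎

**Lemma 10.** *Let $M$ be a diagonalizable matrix. For every $\beta>0$ outside a finite set, there is a bounded linear map $\mathcal M_{\beta+2}\to\mathcal M_\beta$, $f\mapsto z$, such that $\ddot z+t^{-2}Mz=f$.*

*Proof.* We first construct a bounded right inverse $H_\lambda$ of $t\partial_t+\lambda$ on $\mathcal M_\beta$, for $\operatorname{Re}\lambda\ne\beta$. Dilation of time corresponds to dilation of the measure. If $\operatorname{Re}\lambda<\beta$, take
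$$H_\lambda g=-\int_1^\infty s^{\lambda-1}g(st)\,ds.$$

If $\operatorname{Re}\lambda>\beta$, split $g=g_1+g_2$, with measures on $|p|\le1/T$ and $|p|>1/T$. Take
$$H_\lambda g=\int_0^1s^{\lambda-1}g_1(st)\,ds-\int_1^\infty s^{\lambda-1}g_2(st)\,ds.$$
This is bounded because $[g_1](\tau)\le e\|g\|_\beta\tau^{-\beta}$ for *all* $\tau>0$, while $[g_2](st)\le e^{-(s-1)/2}[g_2](t)$ for $s\ge1$ and $t\ge T$. In both cases, integrating $\partial_s(s^\lambda g(st))$ shows that $(t\partial_t+\lambda)H_\lambda g=g$.

For an eigenvalue $\mu$ of $M$, factor $t^2\partial_t^2+\mu=(t\partial_t+\lambda_1)(t\partial_t+\lambda_2)$. On its eigenspace put $g=\partial_t^{-2}f$ and $z=g-\mu H_{\lambda_1}H_{\lambda_2}g$. Then $t^2\ddot z+\mu z=t^2f$. ∎

## 6. Proof of the theorem

Spaces, averages and projections attached to the index $j$ are those of the $j$-th star. Decompose
$$\xi_j=\xi_j^0+\zeta_j,\qquad \xi_j^0\in W_0,\quad \zeta_j\in PX.$$
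The dilation component $\xi_j^0$ is present only when $\gamma=4/3$.

The gravitational term due to the other stars is
$$E_j(y)=\sum_{k\ne j}\int_{B_k}K\big(q_{jk}+z_{jk}+y+\xi_j(y)-y'-\xi_k(y')\big)\,\bar\rho_k(y')\,dy'.$$
Put $\tilde E_j=E_j-\langle E_j\rangle$. The Lagrangian form of (EP) is $\ddot\eta_j+F_j(\xi_j)+E_j=0$. It follows from the two equations
$$\ddot q_j+\ddot z_j+\langle E_j\rangle=0,\qquad \mathcal R_j:=\ddot\xi_j+F_j(\xi_j)+\tilde E_j=0. \tag{13}$$

### Step 1. Multipole expansion

Let $\kappa_{jk}=1$ if $a_j\ne a_k$, and $\kappa_{jk}=2/3$ otherwise. Thus $\kappa=\min\kappa_{jk}$. Increase $T_0$ if necessary. By Lemma 1,
$$K(q_{jk}(t)+x)=t^{-2\kappa_{jk}}K\big(t^{-\kappa_{jk}}(q_{jk}(t)+x)\big)$$
extends holomorphically to $t\in S$ and $|x|<c|t|^{\kappa_{jk}}$. Its $l$-th Taylor coefficient in $x$ is $O(C^l|t|^{-(l+2)\kappa})$.

Since $Y$ is an algebra, $E_j$ is a $Y$-valued holomorphic function of $t\in S$ and of $(z,\xi)$ in a fixed small ball. It has the following properties. Each identity is checked for real arguments and extends by analyticity.

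**(i)** $\tilde E_j=O(|t|^{-3\kappa})$, because the term $l=0$ is constant in $y$. Also $(I+D\xi_j^{\mathsf T})\tilde E_j$ is curl-free, being the pull-back of a gradient.

**(ii)** $P_0\tilde E_j=0$ when $\zeta_j=0$. Indeed, the $j$-th star is then spherical, and the external field has zero flux through its concentric spheres.

**(iii)** The function
$$\mathcal Q_j=\langle E_j\rangle-\sum_{k\ne j}m_kK(q_{jk}+z_{jk})$$
is $O(|t|^{-4\kappa})$, because $\langle y+\xi_k\rangle=0$ for all $k$ cancels the dipole terms. It vanishes when all $\zeta_k=0$, by Newton's theorem for spherical bodies.

Next expand
$$\sum_{k\ne j}m_k\big(K(q_{jk}+z_{jk})-K(q_{jk})\big)=\big(t^{-2}Mz+M_1(t)z+\mathcal P(t,z)\big)_j,$$
where
$$(Mz)_j=\sum_{k\ne j,\ a_k=a_j}m_k\,DK(b_{jk})\,z_{jk}.$$
Here $M_1=o(|t|^{-2})$ in $S$. The remainder $\mathcal P$ is $O(|t|^{-4\kappa})$ and vanishes to second order at $z=0$. The matrix $M$ is symmetric for the mass inner product, hence diagonalizable.

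### Step 2. The fixed point

Define
$$\mathcal N_j=-D\xi_j^{\mathsf T}\ddot\xi_j-\big((I+D\xi_j^{\mathsf T})F_j(\xi_j)-L_j\xi_j\big)-(I+D\xi_j^{\mathsf T})\tilde E_j.$$
Then
$$(I+D\xi_j^{\mathsf T})\mathcal R_j=\ddot\xi_j+L_j\xi_j-\mathcal N_j. \tag{14}$$
We solve the system
$$\begin{aligned}
\ddot\zeta_j+L_j\zeta_j&=P\mathcal N_j,\\
\ddot\xi_j^0&=-P_0\big(F_j(\xi_j)+\tilde E_j\big),\\
\ddot z+t^{-2}Mz&=-M_1z-\mathcal P-\mathcal Q.
\end{aligned} \tag{15}$$

Choose $0<\delta<\epsilon/2$ such that $7\kappa-2-2\delta$ is admissible in Lemma 10. On triples of measures $\mathbf u=(\zeta,\xi^0,z)$, use the complete norm
$$\|\mathbf u\|_*=\sup_{t\ge T}\Big(t^{3\kappa-\delta}[\zeta]_\sharp+t^{3\kappa-3\delta}[\xi^0]_\sharp+t^{7\kappa-2-2\delta}[z]\Big).$$
Define $\mathcal T(\mathbf u)$ by evaluating the right sides of (15) at $\mathbf u$ and applying, respectively, Lemma 9, $\partial_t^{-2}$, and Lemma 10. Suppose $\|\mathbf u\|_*\le1$. For large $T$, Lemma 7 applies.

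*First component.* The second and third terms of $\mathcal N_j$ are curl-free, by (5) and (i). The second vanishes to second order at $\xi_j=0$. Lemmas 7 and 8 give
$$[\mathcal N]_\flat\lesssim[\xi]_\sharp^2+t^{-3\kappa}\lesssim t^{-3\kappa}. \tag{16}$$
So the first component of $\mathcal T(\mathbf u)$ has norm $O(T^{-\delta})$.

*Second component.* By (6) and $P_0L=0$, the function $P_0F(\xi^0+\zeta)$ vanishes to second order on $\{\zeta=0\}$. With (i) and (ii), this gives
$$[P_0(F+\tilde E)]\lesssim[\zeta]_X^2+t^{-3\kappa}[\zeta]_X\lesssim t^{-6\kappa+2\delta}. \tag{17}$$
Since $6\kappa-2\ge3\kappa$, estimate (12) shows that the second component has norm $O(T^{-\delta})$.

*Third component.* By Lemma 7 and (iii),
$$[M_1z+\mathcal P+\mathcal Q]\lesssim o(1)\,t^{-2}[z]+t^{-4\kappa}\big([z]^2+[\zeta]_X\big)\lesssim\big(o(1)+T^{-\delta}\big)t^{-7\kappa+2\delta},$$
where $o(1)$ refers to $T\to\infty$. By Lemma 10, the third component has norm $o(1)$.

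Thus $\mathcal T$ is holomorphic on the unit ball and maps it into a ball of radius $o(1)$. By Cauchy's estimate, it is a contraction of the closed ball of radius $1/2$ when $T$ is large.

Let $\operatorname{Re}\hat u$ be the average of $\hat u$ and its conjugate reflection under $p\mapsto\bar p$. This real-linear operation does not increase norms, and it represents $\operatorname{Re}u(t)$. Hence $\operatorname{Re}\circ\,\mathcal T$ has a fixed point. Its represented functions are real. They solve (15), because the left sides have real coefficients and the right sides are real on real arguments.

### Step 3. Verification

**The equations.** The last equation of (15), together with (N), is the first equation of (13). Next, $\langle\mathcal R_j\rangle=0$, and the second equation of (15) gives $P_0\mathcal R_j=0$. By (14), the first equation of (15) gives $P(I+D\xi_j^{\mathsf T})\mathcal R_j=0$. Therefore
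$$\mathcal R_j=P\mathcal R_j=-P\big(D\xi_j^{\mathsf T}\mathcal R_j\big).$$
Since $\|D\xi_j\|_\infty<1$ and $P$ is orthogonal in $L^2(\bar\rho_j\,dy)$, we conclude that $\mathcal R_j=0$.

**The rates.** Estimate (16) and Lemma 9 give $[\zeta]_\sharp\lesssim t^{-3\kappa}$. The first inequality in (17) then gives $[\xi^0]_X\lesssim t^{2-6\kappa}\le t^{-3\kappa}$. Now (12) proves (1), after replacing $T$ by $2T$.

To prove (2), insert into $\mathcal R_j=0$ the following estimates in $Y$:
$$\ddot\xi_j=O(t^{-3\kappa-2}),\qquad F_j(\xi_j)=L_j\xi_j+O(t^{-6\kappa}),\qquad \tilde E_j=\sum_{k\ne j}m_kDK(q_{jk})\,y+O(t^{-4\kappa}).$$

**Regularity.** Since $H^3\subset C^{1,1/2}(\bar B_j)$, the maps $\eta_j(t,\cdot)$ are diffeomorphisms with disjoint images, and they depend smoothly on $t$. With $J_j=\det D\eta_j$, define
$$u\circ\eta_j=\dot\eta_j,\qquad \rho^{1/n}\circ\eta_j=w_jJ_j^{-1/n}.$$
We have $J_j^{-1/n}-1=O(t^{-3\kappa})$ in $Z$, so $w_jJ_j^{-1/n}-w_j=O(t^{-3\kappa})$ in $H^3$. Thus $u$ and $\rho^{1/n}$ are $C^1$ up to the boundary, and the physical vacuum condition follows from $w_j'(R_j)<0$. So $(\rho,u)$ is a classical solution of (EP). The convergence of the density follows from (1), because $\bar\rho_j$ is Lipschitz and $7\kappa-2-\epsilon\ge3\kappa$.

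**Vorticity.** By the equation, $D\eta_j^{\mathsf T}\ddot\eta_j$ is a gradient. Hence
$$\operatorname{curl}(D\eta_j^{\mathsf T}\dot\eta_j)=\sum_i\nabla\dot\xi_{j,i}\times\nabla\eta_{j,i}$$
is constant in time. It tends to zero by (1), so it vanishes and the flow is irrotational. ∎

## References

[CCL] M. Cheng, X. Cheng, Z. Lin, *Expanding solutions near unstable Lane–Emden stars*, Comm. Math. Phys. 406 (2025); arXiv:2305.10218.

[Ch] S. Chandrasekhar, *An Introduction to the Study of Stellar Structure*, University of Chicago Press, 1939.

[Co] O. Costin, *On Borel summation and Stokes phenomena for rank-1 nonlinear systems of ordinary differential equations*, Duke Math. J. 93 (1998).

[CPD] J. Campos, M. del Pino, J. Dolbeault, *Relative equilibria in continuous stellar dynamics*, arXiv:1001.4866.

[FZ] U. Frisch, V. Zheligovsky, *A very smooth ride in a rough sea*, Comm. Math. Phys. 326 (2014).

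[GSW] J. Gómez, T. Schmid, Y. Wu, *Multisoliton solutions and blow up for the $L^2$-critical Hartree equation*, arXiv:2501.18398.

[HJ] A. Haraux, M. A. Jendoubi, *Convergence of solutions of second-order gradient-like systems with analytic nonlinearities*, J. Differential Equations 144 (1998).

[J] J. Jang, *Nonlinear instability theory of Lane–Emden stars*, Comm. Pure Appl. Math. 67 (2014).

[JS] J. Jang, J. Seok, *On uniformly rotating binary stars and galaxies*, Arch. Ration. Mech. Anal. 244 (2022).

[KMR] J. Krieger, Y. Martel, P. Raphaël, *Two-soliton solutions to the three-dimensional gravitational Hartree equation*, Comm. Pure Appl. Math. 62 (2009); arXiv:0811.3637.

[LZ] Z. Lin, C. Zeng, *Separable Hamiltonian PDEs and turning point principle for stability of gaseous stars*, arXiv:2005.00973.

[Mc] R. McCann, *Stable rotating binary stars and fluid in a tube*, Houston J. Math. 32 (2006).

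[MSa] C. Marchal, D. Saari, *On the final evolution of the $n$-body problem*, J. Differential Equations 20 (1976), 150–186.

[MSh] S. Miao, S. Shahshahani, *On tidal energy in Newtonian two-body motion*, arXiv:1708.04307.

[P] S. Parmeshwar, *Global existence for the $N$ body Euler–Poisson system*, arXiv:1910.08600.

[SW] T. Schmid, Y. Wu, *On soliton clusters and collision blow up for the $L^2$-critical Hartree equation*, arXiv:2606.30640.

[W] Y. Wu, *Existence of multisoliton solutions of the gravitational Hartree equation in three dimensions*, arXiv:2407.18686.

[WY] Z. Wang, G. Yu, *No infinite spin in the $n$-body problem in all dimensions*, arXiv:2609.33250.
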